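\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bbR{{\mathbb R}}
\def\bbN{{\mathbb N}}
\def\bbC{{\mathbb C}}
\def\calT{{\mathcal T}}
\def\calI{{\mathcal I}}
\def\calK{{\mathcal K}}
\def\calV{{\mathcal V}}
\def\calB{{\mathcal B}}
\def\calO{{\mathcal O}}
\def\ii{{\rm i}}
\def\eps{\varepsilon}
\def\sgn{{\rm sgn}}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\medskip}

\title[Euler equations on domains with an obtuse corner]{Non-uniqueness for the Euler Equations on Planar Domains with One Obtuse Corner}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a single corner with angle in $(\frac\pi2,\pi)$ is enough for Yudovich's uniqueness theorem to fail. On every bounded simply connected domain with such a corner we find a continuous initial vorticity, smooth away from the corner and with support meeting the boundary only there, that gives rise to a continuum of solutions to the unforced Euler equations with bounded vorticity. This settles the uniqueness problem for all convex polygons: uniqueness holds precisely for rectangles and non-obtuse triangles. It also yields non-uniqueness on the symmetric L-shaped domain. The solutions differ by an infinite chain of echoes, powered by the fluid moving back and forth around the corner. We produce this motion without any force, by adding small vortex structures near the corner through a Newton iteration in complex time.
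\end{abstract}

\maketitle

\section{Introduction}

The vorticity $\omega$ and velocity $u$ of an ideal incompressible fluid in a bounded simply connected domain $\Omega\subseteq\bbR^2$ with impermeable boundary satisfy the Euler equations
\begin{equation}\label{1.1}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\psi,\qquad \Delta\psi=\omega,\qquad \psi(t,\cdot)\in H^1_0(\Omega),
\end{equation}
where $\nabla^\perp:=(-\partial_2,\partial_1)$. Yudovich \cite{Yud} proved that on smooth domains, each bounded initial vorticity has exactly one bounded evolution. Whether this remains true on irregular domains, and in particular on convex ones, is the question that motivates the work of Han and Zlato\v s \cite{HZ}. We show that one obtuse corner makes the answer negative, whatever the rest of the domain looks like.

\head{Prior Existence and Uniqueness Results}

Existence requires no regularity of $\partial\Omega$, by a result of G\'erard-Varet and Lacave \cite{GL}. Uniqueness for all bounded initial vorticities was obtained on rectangles by Bardos, Di Plinio, and Temam \cite{BDT}. Lacave, Miot, and Wang \cite{LMW} and Di Plinio and Temam \cite{DT} extended it to piecewise smooth domains whose corners are sectors with angles at most $\frac\pi2$. At larger angles the velocity is no longer log-Lipschitz. Agrawal and Nahmod \cite{AN2} overcame this difficulty on some domains without corners, including $C^{1,\gamma}$ domains with $\gamma>\frac12$ and convex $C^{1,\gamma}$ domains with $\gamma>0$.

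The uniqueness results that allow obtuse corners restrict the initial vorticity. It is constant near the boundary in the papers of Lacave \cite{Lac}, Lacave and Zlato\v s \cite{LZ}, and Han and Zlato\v s \cite{HZ,HZ2}, with \cite{HZ} covering all convex domains and both signs of the vorticity. In \cite{AN1} it is non-negative and supported on one side of the bisector of the corner. Propagation and loss of higher regularity at corners were recently studied in \cite{JChoi,Guo}.

In the whole plane, non-uniqueness is known for {\it unbounded} vorticities. Vishik \cite{Vis} proved it in the presence of a force, and unforced examples appear in recent preprints of Choi \cite{HChoi}, Coiculescu \cite{Coi}, and Hou, Qin, Song, and Zhang \cite{HQSZ}. There the unbounded vorticity supplies arbitrarily fast instabilities. Here the corner will have to do so.

\head{Definitions and Main Results}

A {\it Yudovich solution} with initial condition $\omega_0\in L^\infty(\Omega)$ is a function $\omega\in L^\infty((0,\infty)\times\Omega)$ such that, with $u$ from \eqref{1.1},
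\[
\int_0^\infty\!\!\int_\Omega\omega\,(\partial_t\varphi+u\cdot\nabla\varphi)=-\int_\Omega\omega_0\,\varphi(0,\cdot)\qquad\forall\,\varphi\in C_c^\infty([0,\infty)\times\Omega).
\]
These are the global weak solutions from the Yudovich class considered in \cite{HZ}. Our only hypothesis on the boundary is local.

\begin{itemize}
\item[{\bf (H)}] $\Omega\subseteq\bbR^2$ is a bounded simply connected domain, and its intersection with some disc centered at $0\in\partial\Omega$ is a sector with angle $\frac\pi2(1+\alpha)$, where $\alpha\in(0,1)$.
\end{itemize}

\begin{theorem}\label{T.1.1}
Assume {\bf (H)}. There is $\omega_0\in C(\bar\Omega)\cap C^\infty(\bar\Omega\setminus\{0\})$ with ${\rm supp}\,\omega_0\cap\partial\Omega=\{0\}$ such that for each $T>0$, there is a continuum of Yudovich solutions with initial condition $\omega_0$, no two of which coincide on $(0,T)$. The support of $\omega_0$ can be taken in any given neighborhood of $0$.
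\end{theorem}

{\it Remarks.} 1. If $\Omega$ is convex, then \cite[Theorem 1.1]{HZ} gives uniqueness whenever ${\rm supp}\,\omega_0\cap\partial\Omega=\emptyset$. So that hypothesis cannot be relaxed by even one point.

2. The same theorem shows that on convex domains, all Yudovich solutions are transported by their flows and no particle reaches the boundary. Hence the non-uniqueness is not caused by creation of vorticity at the boundary.
\smallskip

Together with \cite{DT,LMW}, this gives a complete answer for convex polygons.

\begin{cor}\label{C.1.2}
On a convex polygon, Yudovich solutions are unique for all $\omega_0\in L^\infty$ if and only if no angle exceeds $\frac\pi2$, that is, if and only if the polygon is a rectangle or a non-obtuse triangle.
\end{cor}

Odd reflection turns an obtuse corner into a reentrant one, so every angle in $(\pi,2\pi)$ also occurs as the only angle above $\frac\pi2$ in a counterexample.

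\begin{cor}\label{C.1.3}
The conclusion of Theorem \ref{T.1.1} holds on any simple polygon that is symmetric about a line through a reentrant vertex $0$, such as $(-1,1)^2\setminus[0,1)^2$.
\end{cor}

We do not treat non-symmetric polygons in which all angles above $\frac\pi2$ are reentrant.

Let us describe the proof informally. Near the corner, the fluid mainly follows a singular potential flow that carries it from one side to the other, with some amplitude $a(t)$. A passage around the corner shears a thin layer along the boundary very strongly. If $a$ changes sign infinitely often as $t\to0$, this happens infinitely often in any interval $(0,T)$. We place finely oscillating wave packets in a sequence of such layers. Each creates almost no velocity, unless it is modulated by the packet below it. In that case the next passage turns it into an active wave, which modulates the packet above it. This is the echo effect known from plasmas \cite{GOM} and shear flows \cite{BM,DZ,VMW}. The response of a packet will be quadratic, so both the silent and the active chain are stable. As in \cite{HChoi,HQSZ}, we select between them by a seed at a scale that tends to zero.

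The second task is to make $a(t)$ oscillate like $e^{-c/t^3}\sin(\pi/t^3)$ with no force available. This is delicate because Euler flows with H\"older continuous vorticity typically have trajectories that are analytic in time \cite{Ser,ZF}. We use truncated Bahouri--Chemin vortices \cite{BC}, whose strain is large while their vorticity is small. A tiny oscillation at the center of such a vortex acts on the fluid through its Reynolds stress, as in \cite{DS,Shn}. We show that it can imitate a given holomorphic function of time, with an arbitrarily small relative loss of the domain of holomorphy. A Newton iteration then produces the required $a$.

\head{Organization of the Paper}

In Section \ref{S2} we define the initial data and reduce all the results to two lemmas. Lemma \ref{L.2.3}, on the chain of echoes, is proved in Section \ref{S3}. Lemma \ref{L.2.2}, on the oscillation at the corner, is proved in Section \ref{S4}. Its main ingredient is Lemma \ref{L.4.2}, a statement about the Euler equations in the whole plane, which we prove in Section \ref{S5}.

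\section{Proofs of Theorem \ref{T.1.1} and Corollaries \ref{C.1.2} and \ref{C.1.3}}\label{S2}

We write $f\lesssim g$ for $f\le Cg$, and $f\approx g$ when also $g\lesssim f$. The imaginary unit is $\ii$, and
\[
\kappa:=1-\alpha,\qquad\theta:=\kappa/4.
\]
Let $\calT$ be a conformal map of $\Omega$ onto the upper half-plane that sends the corner to $0$. We use its values $z=x+\ii y$ as coordinates. By Schwarz reflection, after a dilation of $z$ the area element of $\Omega$ near $0$ is $dA=\iota(z)^{-1}|z|^{-\kappa}dxdy$, with $\iota>0$ smooth and $\iota(0)=1$. All our vorticities will be supported in this neighborhood of $0$. We have
\[
\psi(z)=\int G(z,z')\omega(z')\,dA(z'),\qquad G(z,z'):=\frac1{2\pi}\ln\frac{|z-z'|}{|z-\bar z'|},
\]
and particles move according to $(\dot x,\dot y)=\iota|z|^\kappa(-\psi_y,\psi_x)$. Note that
\begin{equation}\label{2.1}
|\nabla_zG|\lesssim\min\{|z-z'|^{-1},\,y'|z-z'|^{-2}\}.
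\end{equation}
The leading part of $\psi$ at the corner is $-a(t)y$, where
\begin{equation}\label{2.2}
a(t):=-\psi_y(t,0)=\frac1\pi\int\hat y\,\omega\,dA,\qquad\hat y:=\frac y{|z|^2}.
\end{equation}
Its flow is a translation in the coordinate $\tau$ defined by
\[
\tau(x,y):=\int_0^x(r^2+y^2)^{-\kappa/2}dr,\qquad\text{and we let}\qquad\tau_\pm:=\tau\pm c_0y^\alpha,
\]
with $c_0:=\int_0^\infty(r^{-\kappa}-(r^2+1)^{-\kappa/2})dr>0$. Then $dA=\iota^{-1}d\tau dy$ and
\begin{equation}\label{2.3}
|z|^\alpha\approx|\tau|+y^\alpha,\qquad|\tau(x,y)-\tau(x,0)|\le c_0y^\alpha,\qquad|\partial_y\tau|\lesssim y^{-\kappa}.
\end{equation}
For $x\ge0$ we have $\tau_+(x,y)-\tau(x,0)=\int_x^\infty(r^{-\kappa}-(r^2+y^2)^{-\kappa/2})dr$, so by symmetry
\begin{equation}\label{2.4}
|\tau_\pm(x,y)-\tau(x,0)|+y|\partial_y\tau_\pm|\lesssim y^2|z|^{\alpha-2}\qquad\text{when }\pm x\ge0.
\end{equation}

Given a solution whose vorticity vanishes near $\partial\Omega$, we follow a boundary particle $b(t)\in\bbR$ that starts at the corner. It is defined by $\tau(b,0)=s$ and
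\[
\dot s=-\iota(b)\psi_y(t,b),\qquad s(0)=0.
\]
For $j\in\bbN$ let $\xi_j:=\tau+(-1)^jc_0y^\alpha-s(t)$, which only depends on the parity of $j$. Then
\begin{equation}\label{2.5}
\xi_j-\xi_{j+1}=(-1)^j2c_0y^\alpha,\qquad\dot\xi_j=\iota(b)\psi_y(b)-\iota(z)\psi_y(z)+\dot y\,\partial_y\xi_j,
\end{equation}
the latter along particle trajectories.

\head{The Initial Data}

For $j\in\frac13\bbN$ let
\[
h_j:=e^{-j},\qquad\sigma_j:=h_j^\alpha,\qquad R_j:=h_j^{3/4},\qquad N_j:=h_j^{-\theta},\qquad k_j:=\frac{N_j}{\sigma_j}=\frac{R_j^\kappa}{h_j}.
\]
We will choose a small $w>0$, then $A>0$, and then a large $j_0\in\bbN$. The motion we want at the corner is
\[
s_*(t):=e^{-3\alpha\nu(t)/4}\sin\pi\nu(t),\qquad\nu(t):=j_0+t^{-3}.
\]
For integers $j>j_0$ define $t_j$ by $\nu(t_j)=j$, and let $I_j:=[t_{j+1},t_j]$. On $I_j$, the function $s_*$ has sign $(-1)^j$ and maximal size $\approx R_j^\alpha$. Since $|I_j|\gtrsim j^{-4/3}$ uniformly in $j_0$, for all large $j_0$ we have
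\begin{equation}\label{2.6}
B_j:=\frac A{N_j|I_j|}\le h_j^{0.9\theta}.
\end{equation}
Let $\bar\xi_j:=(-1)^j2c_0(1+e^{-\alpha})^{-1}\sigma_j$, so that $\bar\xi_j-\bar\xi_{j+1}=(-1)^j2c_0\sigma_j$. With each integer $j>j_0$ we associate the moving coordinates
\[
p:=\frac{\xi_{j+1}-\bar\xi_{j+1}}{w^2\sigma_j},\qquad q:=\frac{y-h_j}{wh_j}
\]
and the boxes $E_j'(t):=\{|p|,|q|\le1\}$ and $E_j(t):=\{|p|,|q|\le2\}$. Fix $\chi\in C_c^\infty((-1,1);[0,1])$ with $\chi=1$ on $[-\frac12,\frac12]$, and let
\[
\bar\omega^j(t):=B_j\chi(p)\chi(q)\cos(2k_{j+1}\xi_{j+1}+k_j\xi_j).
\]
The function $\omega_0^j:=\bar\omega^j(0)$ does not depend on the solution. We call it a {\it wave}.

For some $i\in\frac13\bbN\setminus\bbN$ we will also use {\it cells}. These are smooth functions $\omega_0^i$, supported in $\{|z-\ii h_i|\le\frac{h_i}{100}\}$, such that with $B_i:=\|\omega_0^i\|_\infty$,
\begin{equation}\label{2.7}
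\|\omega_0^i\|_{L^1(\Omega)}\le h_i^3\qquad\text{and}\qquad\sum_iB_i<\infty.
\end{equation}
For them we let $E_i(t):=\{|\ln\frac y{h_i}|\le\frac1{10},\ |\tau-s(t)|\le\sigma_i\}$. Waves and cells are together called {\it blobs}, and $h_i$ is the {\it height} of blob $i$. Our initial condition $\omega_0$ is the sum of all the blobs. It has the regularity and the support required in Theorem \ref{T.1.1}.

For large $n\in\bbN$ and $g\in[0,1]$, we define $\omega_{n,g}$ as follows. We solve \eqref{1.1} with initial condition $\sum_{i\le n}\omega_0^i$ until time $t_{n+2}$. At that time we add the {\it seed}
\begin{equation}\label{2.8}
gB_{n+1}\chi(p)\chi(q)\cos(k_{n+1}\xi_{n+1}),
\end{equation}
with $p,q$ associated with $n+1$, and then we continue to solve \eqref{1.1}. From time $t_{n+2}$ on, the seed counts as wave $n+1$. These vorticities are smooth and compactly supported, and the Biot--Savart kernel of $\Omega$ differs from the planar one by a locally smooth kernel. So the classical theory \cite[Chapter 4]{MB} gives existence, uniqueness, and continuous dependence on $g$ for as long as the support stays in a compact subset of $\Omega$.

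Let $\omega^i(t)$ be blob $i$ transported by the flow of $\omega_{n,g}$, and $\psi^i$ its stream function. The {\it particles of a cell} are those in its support, and the {\it particles of wave $j$} are those that belong to $E_j'(t)$ at some time. Let
\[
\rho_j(t):=\max\{h_j,|b(t)|\},\qquad K_j(t):=(\rho_j/h_j)^\kappa.
\]
By \eqref{2.3}, on $E_j(t)$ we have $|z|\approx\rho_j$ and $|z-b|\lesssim\sigma_j\rho_j^\kappa=K_jh_j$. For functions $\phi$ vanishing on $\bbR$, let
\[
[\phi]_j:=\sup_{z\in E_j(t)}\left(\frac{\rho_j^\kappa|\phi_x(z)|}{h_j}+\frac{|\iota(z)\phi_y(z)-\iota(b)\phi_y(b)|}{\sigma_j}\right).
\]
Then \eqref{2.3} and \eqref{2.5} show that particles in $E_j(t)$ satisfy
\begin{equation}\label{2.9}
h_j^{-1}|\dot y|+\sigma_j^{-1}(|\dot\xi_0|+|\dot\xi_1|)\lesssim[\psi]_j.
\end{equation}
If $\hat E_j$ is the smallest rectangle with base on $\bbR$ that contains $E_j(t)$ and $b$, then
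\begin{equation}\label{2.10}
[\phi]_j\lesssim\frac{\rho_j^\kappa}{h_j}\sup_{E_j\cup\{b\}}|\nabla\phi|\qquad\text{and}\qquad[\phi]_j\lesssim\rho_j^\kappa\sup_{\hat E_j}\big(|\nabla\phi|+|\nabla^2\phi|\big).
\end{equation}
All constants below are independent of $n$, $g$, and the indices of the blobs.

\begin{lemma}\label{L.2.1}
There is $T_0>0$ such that all $\omega_{n,g}$ exist on $[0,T_0]$, the particles of each blob $j$ stay in $E_j(t)$ during this time, and for all blobs $i,j$,
\begin{equation}\label{2.11}
\|\nabla\psi^i\|_\infty\lesssim B_ih_i\rho_i^{-\kappa},\qquad[\psi^i]_j\lesssim B_i\min\{1,(\rho_j/\rho_i)^\kappa\}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that up to some time, $b$ is small and each $\omega^i$ is supported in $E_i(t)$. Integrating \eqref{2.1} over the strip $\{0<y'<2h_i\}$ gives the first bound. If $i\ge j$, the first inequality in \eqref{2.10} now yields $[\psi^i]_j\lesssim B_i(h_i/h_j)^\alpha$. If $i<j$, we use that the odd extension of $\psi^i$ is harmonic on $\{|y|<e^{-1/10}h_i\}$. So $|\nabla^2\psi^i|\lesssim B_i\rho_i^{-\kappa}$ on $\hat E_j$, and the second inequality in \eqref{2.10} applies. This proves \eqref{2.11}. Since $\sum_iB_i<\infty$, we get $[\psi]_j\lesssim1$ and $|\dot s|\lesssim1$. By \eqref{2.9}, a continuity argument now finishes the proof.
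\end{proof}

The next two lemmas contain the substance of the paper.

\begin{lemma}\label{L.2.2}
For all small enough $w>0$ and all $A>0$, one can choose $j_0$ and cells satisfying \eqref{2.7}, with all blobs in any given neighborhood of $0$, so that
\begin{equation}\label{2.12}
\sup_{0\le t\le t_j}|s(t)-s_*(t)|\lesssim t_jR_j^\alpha
\end{equation}
holds for all large $j\in\bbN$ and all $\omega_{n,g}$ with $n\ge\frac34j$.
\end{lemma}

For any solution $\omega$, let
\[
\calO_j(\omega):=2c_0k_j\max\big|y(t_{j+1})^\alpha-y(0)^\alpha\big|,
\]
with the maximum over all particles starting in $E_j'(0)$. This number is determined by the velocity on $[0,t_{j+1}]$.

\begin{lemma}\label{L.2.3}
For all small enough $w>0$ there are $A>0$ and $g_*\in(0,1)$, independent of $j_0$ and of the cells, with the following property. If \eqref{2.7} and \eqref{2.12} hold, then for all large $j$ and all $n\ge j$ we have $\calO_j(\omega_{n,0})<1$ and $\calO_j(\omega_{n,g_*})>2$.
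\end{lemma}

\begin{proof}[Proof of Theorem \ref{T.1.1}]
Take $w,A$ from Lemma \ref{L.2.3} and then $\omega_0$ from Lemma \ref{L.2.2}. Given $T>0$, fix a large $j$ with $t_j<\min\{T,T_0\}$. For any $c\in[1,2]$ and $n\ge j$, continuity in $g$ yields $g_n$ with $\calO_j(\omega_{n,g_n})=c$.

The functions $\omega_{n,g_n}$ are uniformly bounded, their initial values converge uniformly to $\omega_0$, and their seeds converge uniformly to $0$. Their velocities are bounded in $L^2(\Omega)$, and locally bounded and log-Lipschitz uniformly in $n$ and $t$. By the equation and the Arzel\`a--Ascoli theorem, along a subsequence the vorticities converge weakly-$*$, uniformly in $t\in[0,T_0]$. The velocities then converge locally uniformly. The limit $\omega$ is therefore a weakly-$*$ continuous solution on $[0,T_0]$ with initial condition $\omega_0$. We extend it past $T_0$ using \cite[Theorem 1]{GL}, which provides a Yudovich solution for any bounded initial vorticity on any bounded simply connected domain.

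By Lemma \ref{L.2.1}, the trajectories starting in $E_j'(0)$ stay in a fixed compact subset of $\Omega$. So they converge uniformly to those of $\omega$, which are unique. Hence $\calO_j(\omega)=c$, and different $c$ give solutions that differ on $(0,T)$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{C.1.2} and \ref{C.1.3}]
If no angle of a polygon exceeds $\frac\pi2$, then uniqueness holds by \cite[Theorem 1.1]{LMW}. Any other convex polygon satisfies {\bf (H)} after a translation. The exterior angles add up to $2\pi$, so a convex polygon with no obtuse angle is a triangle or a rectangle.

In Corollary \ref{C.1.3}, each half of the polygon satisfies {\bf (H)}. Extend the corresponding $\omega_{n,g}$ and their stream functions oddly. These vorticities vanish near the axis, so the extensions solve \eqref{1.1} on the whole polygon, and the previous proof applies.
\end{proof}

\section{Proof of Lemma \ref{L.2.3}}\label{S3}

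In this section $j$ is a large integer with $j\le n+1$, and $o(1)$ refers to $j\to\infty$, uniformly in $n$, $g$, and the particle. Constants may depend on the initial data, except in the last step. From \eqref{2.12} with index $\min\{j+l,\lfloor\frac43n\rfloor\}$ we see that for all $l\ge0$,
\begin{equation}\label{3.1}
\rho_j\lesssim R_j\qquad\text{and}\qquad K_j/N_j\lesssim e^{-3\theta l}+N_j^{-1}\qquad\text{on }[0,t_{j+l}].
\end{equation}

\head{Each Wave Interacts with Only One Other}

At a time when $b\ge0$, we call waves $i-1$ and $i$ {\it partners} if $i$ is even. When $b<0$, we do so if $i$ is odd. Let $j^*$ be the partner of $j$, with $\psi^{j^*}:=0$ if that wave is absent. We claim that
\begin{equation}\label{3.2}
[\psi-\psi^j-\psi^{j^*}]_j\lesssim h_j^{5\theta/4}\qquad\text{on }[0,t_j].
\end{equation}

If $i$ is a cell, then \eqref{2.7} gives $|\nabla\psi^i|\lesssim h_i^2$ and $|\nabla^2\psi^i|\lesssim h_i$ at distance $\gtrsim h_i$ from its support. So $[\psi^i]_j\lesssim h_i\rho_j^\kappa$ by \eqref{2.10}, and all the cells contribute $O(\rho_j^\kappa)=O(h_j^{3\theta})$. This estimate, \eqref{2.6}, and \eqref{2.11} also show that $[\psi]_i\lesssim\rho_i^{0.9\theta}$ for every wave $i$. Hence during $[0,t_j]$, the coordinates $(p,q)$ of its particles change by $O(f_i)$, where
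\[
f_i:=\max\{h_i,R_j\}^{0.9\theta}\ge N_i^{-1}.
\]
The flow preserves $dA$, and the wave initially oscillates in $p$ with frequency $\approx N_i$. One integration by parts therefore gives, for any function $\Phi$ of $(p,q)\in[-2,2]^2$,
\[
\Big|\int\omega^i\Phi\,dA\Big|\lesssim f_iB_i\sigma_ih_i\|\Phi\|_{C^1}.
\]
On $E_i(t)$ we have $|\nabla_{p,q}x|\lesssim K_ih_i$ and $|\nabla_{p,q}y|\lesssim h_i$. Taking $\Phi=\nabla_z^mG(z,\cdot)$, which vanishes on $\bbR$, we find for $m=1,2$ that
\begin{equation}\label{3.3}
|\nabla^m\psi^i(z)|\lesssim f_iB_i\sigma_ih_i^2(K_ih_i)^{-1-m}\le f_iB_ih_i^{2-m}\rho_i^{-\kappa}\qquad\text{if }{\rm dist}(z,E_i(t))\gtrsim K_ih_i.
\end{equation}

This distance condition holds for $z=b$, and for $z\in E_j(t)$ when $i\notin\{j,j^*\}$. When $|b|\le C\max\{h_i,h_j\}$ and $z\in E_j(t)$, or $|b|\le Ch_i$ and $z=b$, it follows from the difference of heights. Otherwise let $i'\in\{i,i+1\}$ satisfy $(-1)^{i'}=\sgn\,b$. Then \eqref{2.4} and \eqref{2.5} show that on $E_i(t)$,
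\[
\tau(x,0)-\tau(b,0)=\bar\xi_{i'}\big(1+O(w)+O(C^{\alpha-2})\big),
\]
and similarly on $E_j(t)$. We have $i'=j'$ only for $i\in\{j,j^*\}$, so for small $w$ and large $C$ the $x$-coordinates differ by $\gtrsim\sigma_i|b|^\kappa=K_ih_i$. Finally, $K_jh_j\le e^{-\alpha(j-i)}K_ih_i$ for $i<j$. So the condition holds on all of $\hat E_j$ once $j-i$ exceeds a constant.

We use the second inequality in \eqref{2.10} for these last $i$, and the first for the other waves $i\notin\{j,j^*\}$. By \eqref{3.3}, the sum of their $[\psi^i]_j$ is at most a multiple of
\[
\sum_if_iB_i\min\{1,(R_j/h_i)^\kappa\}\lesssim R_j^{1.8\theta}=h_j^{1.35\theta}.
\]
This proves \eqref{3.2}. Together with \eqref{2.11} it yields
\begin{equation}\label{3.4}
[\psi]_j\lesssim B_j\approx(N_j|I_j|)^{-1}\qquad\text{on }[0,t_j].
\end{equation}

\head{Early Times}

For $j\le n$, let $\delta_j(t)$ be the supremum of $k_j|\xi_i(t')-\xi_i(0)|$ over $i\in\{0,1\}$, $t'\le t$, and the particles of wave $j$. Put $\delta_j:=0$ for absent waves. Then $|\omega^j-\bar\omega^j|\lesssim B_j\delta_j$, and we claim that on $[0,t_j]$,
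\begin{equation}\label{3.5}
\|\nabla\psi^j\|_\infty\lesssim B_jh_j\rho_j^{-\kappa}\big(N_j^{-1/2}+(K_j/N_j)^{1/2}\delta_j\big).
\end{equation}
For $\lambda\lesssim1$, split $\nabla_zG=G_1+G_2$ by a smooth cutoff at $|z-z'|=\lambda h_j$, with $G_1$ the singular part. Over the strip $\{0<y'<2h_j\}$, the integral of $|G_1|$ is $O(\lambda h_j)$. We also have $|\nabla_{z'}G_2|\lesssim(\lambda h_j+|z-z'|)^{-2}$, and the integral of this bound is $O(\lambda^{-1})$.

For $\bar\omega^j$, we integrate the $G_2$ term by parts in $y'$, keeping fixed the $\xi_i$ with $(-1)^ib\ge0$. In this direction $z'$ has bounded derivative by \eqref{2.3} and \eqref{2.4}, while the phase has derivative $\approx N_j/h_j$ by \eqref{2.5}. The choice $\lambda=N_j^{-1/2}$ gives the first term in \eqref{3.5}.

For $\omega^j-\bar\omega^j$, take $\lambda=(K_j/N_j)^{1/2}$. We may assume that $\lambda\delta_j$ is small, because otherwise \eqref{2.11} suffices. For $G_1$ we use the pointwise bound. For $G_2$ we use that each particle is within $O(\lambda^2\delta_jh_j)$ of the point that has its initial values of $(p,q)$. This gives the second term. The variation of $\iota$ only causes relative errors $O(R_j)$, and \eqref{3.5} follows.

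From \eqref{2.9}, \eqref{3.2}, and \eqref{3.5} we obtain, for $t\le\min\{t_j,t_{n+2}\}$,
\begin{equation}\label{3.6}
|I_j|\,\dot\delta_j\lesssim(K_j/N_j)^{1/2}(\delta_j+\delta_{j^*})+h_j^{\theta/4}.
\end{equation}
Since $t_j\lesssim j|I_j|$, this and \eqref{3.1} show that for $l\ge2$,
\[
\delta_j(t_{j+l})\lesssim\big(e^{-\theta l}+jN_j^{-1/2}\big)\max_{|i-j|\le1}\delta_i(t_{j+l})+jh_j^{\theta/4}.
\]
Here $\delta_{j+1}(t_{j+l})\le\delta_{j+1}(t_{j+1+l})+C$ by \eqref{3.4}. If $l$ is large, taking the maximum over all large $j\le n$ shows that $\delta_j(t_{j+l})\lesssim1$. Hence the numbers
\[
e_l:=\limsup_{j\to\infty}\ \sup_{n\ge j,\ g\in[0,1]}\delta_j(t_{j+l})\qquad(l\ge2)
\]
tend to $0$ as $l\to\infty$. They are non-increasing in $l$, and all finite by \eqref{3.4}.

Now fix $l\ge1$. We call $t\in I_{j+l}$ {\it typical} when $\mathsf t:=\nu(t)-j-l$ lies in a fixed, but arbitrary, compact subset of $(0,1)$. At typical times, \eqref{2.12} yields $\sgn\,b=(-1)^{j+l}$, $K_j\approx N_j$, and
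\begin{equation}\label{3.7}
|b|^\kappa=(1+o(1))\lambda(t),\qquad\lambda(t):=R_{j+l}^\kappa V(\mathsf t),\qquad V(\mathsf t):=\big(\alpha e^{-3\alpha\mathsf t/4}\sin\pi\mathsf t\big)^{\kappa/\alpha}.
\end{equation}
So $j^*=j+1$ for odd $l$, and $j^*=j-1$ for even $l$. By \eqref{3.4}, the remaining times change $k_j\xi_0$ and $k_j\xi_1$ by an arbitrarily small amount if the compact set is large. They can therefore be ignored in estimates with errors $o(1)$.

Let $l\ge2$. Gr\"onwall's inequality and \eqref{3.6}, for both $j$ and $j^*$, bound $\delta_j+\delta_{j^*}$ on $I_{j+l}$ by $C(\delta_j+\delta_{j^*})(t_{j+l+1})+o(1)$, with $C$ independent of $l$. The upper limit of this is at most $2Ce_l$ for odd $l$, and at most $2Ce_{l+1}$ for even $l$. Inserting this in \eqref{3.6} gives
\begin{equation}\label{3.8}
e_l\le e_{l+1}+Ce^{-\theta l}e_l\quad\text{for all }l\ge2,\qquad e_l\le Ce_{l+1}\quad\text{for even }l\ge2.
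\end{equation}
Summing the first inequality from $l$ to $\infty$ shows that $e_l=0$ for all large $l$.

\head{One Echo}

Fix an odd $l\ge1$ and assume that $e_{l+1}=0$. During $I_{j+l}$, the heights of the particles of waves $j$ and $j+1$ change by $O(h_j/N_j)$, due to \eqref{3.4}. At typical times, \eqref{2.4}, \eqref{2.5}, \eqref{2.11}, and \eqref{3.2} give
\[
|\dot\xi_{j+1}|\lesssim\sigma_j\big(B_j/K_j+h_j^{5\theta/4}\big).
\]
So $k_j\xi_{j+1}$ changes by $o(1)$ during $I_{j+l}$.

Write $\partial_xG(z,z')=H(x-x',y,y')$, and let $j\le n$. Consider a particle of wave $j$ whose coordinates $(\xi_{j+1},y)$ at time $t_{j+l}$ are $(\xi,y)$. We claim that at typical times its vertical speed is
\begin{equation}\label{3.9}
\sum_{i=j}^{j+1}\int\lambda H\big(\lambda(\xi-\xi'),y,y'\big)\,\omega^i(t_{j+l+1};\xi',y')\,d\xi'dy'+o(B_jh_j),
\end{equation}
with $\omega^i$ written in the coordinates $(\xi_{j+1},y)$. Indeed, by \eqref{3.2} only these two waves matter, and we write their contributions as integrals over their particles. By \eqref{2.1}, the particles at distance less than $\epsilon h_j$ or more than $h_j/\epsilon$ contribute $O(\epsilon B_jh_j)$ to either expression. For the other ones, \eqref{2.4}, \eqref{3.7}, and the previous paragraph give $x-x'=\lambda(\xi-\xi')+o(h_j)$, and the rescaled kernel is uniformly continuous there. This proves \eqref{3.9}.

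Since $e_{l+1}=0$, we have $\omega^j=\bar\omega^j+o(B_j)$ at time $t_{j+l+1}$. For fixed $\xi'$, the function $\bar\omega^j$ oscillates in $y'/h_j$ with frequency $\approx N_j$. The rescaled kernels lie in a compact subset of $L^1$ of a strip, so the term $i=j$ in \eqref{3.9} is $o(B_jh_j)$ by the Riemann--Lebesgue lemma. It now follows from \eqref{2.5} that during $I_{j+l}$, the phase $k_j\xi_j$ of our particle decreases by $\Theta_j(\xi,y)+o(1)$, where
\[
\Theta_j(\xi,y):=(-1)^{j+1}\frac{2c_0\alpha k_j}{y^\kappa}\int_{I_{j+l}}\!\int\lambda H\big(\lambda(\xi-\xi'),y,y'\big)\,\omega^{j+1}(t_{j+l+1};\xi',y')\,d\xi'dy'dt.
\]
Here $y-y'\approx h_j$, so $|\Theta_j|+h_j|\partial_y\Theta_j|\lesssim1$. We conclude that
\begin{equation}\label{3.10}
\omega^j(t_{j+l})=B_j\Re\big[e^{\ii k_j\xi_j}\,\Xi_j(\xi_{j+1},y)\big]+o(B_j),\qquad\Xi_j:=\chi(p)\chi(q)e^{2\ii k_{j+1}\xi_{j+1}+\ii\Theta_j}.
\end{equation}
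By \eqref{2.8}, the first formula also holds for $j=n+1$, with $\Xi_{n+1}:=g\chi(p)\chi(q)$ if $l=1$ and $\Xi_{n+1}:=0$ if $l\ge3$.

We next insert \eqref{3.10} in the definition of $\Theta_{j-1}$, in which $\xi$ and $\xi'$ are values of $\xi_j$. Replace the variable $y'$ by $\xi'':=\xi'-(-1)^j2c_0(y')^\alpha$, the corresponding value of $\xi_{j+1}$. For fixed $\xi''$, the integral in $\xi'$ is concentrated on $|\xi-\xi'|\lesssim\sigma_j/N_j$. There $y'$ varies by $o(h_j)$, so we can replace it by its value at $\xi'=\xi$. For $y>y'$ and $\mu>0$ we have
\[
\int_\bbR H(x,y,y')e^{-\ii\mu x}dx=-\ii e^{-\mu y}\sinh\mu y'.
\]
Since $k_{j-1}\sigma_jB_j|I_{j+l-1}|\to Ae^{-\alpha-\theta}$, we obtain for $j\le n+1$,
\begin{equation}\label{3.11}
\begin{split}
\Theta_{j-1}&=\Im\big[Z_{j-1}(p,q)\,e^{\ii k_j\xi_j}\big]+o(1),\\
Z_{j-1}(p,q)&:=(-1)^jAw^2\int_{-1}^1\Gamma_l(1+wq,1+wq')\,\Xi_j(p',q')\,dp'.
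\end{split}
\end{equation}
Here $(p,q)\in[-2,2]^2$ are the coordinates of wave $j-1$ and $(p',q')$ are those of wave $j$, with $q'$ determined by
\[
(1+wq')^\alpha=1+(-1)^jw^2(e^\alpha p-p')/(2c_0).
\]
So $q'=O(w)$ and $\chi(q')=1$. The function $\Gamma_l$ is given by
\[
\Gamma_l(Y,Y'):=e^{-\alpha-\theta}\Big(\frac{Y'}{eY}\Big)^\kappa\int_0^1\exp(-e\mu_lY)\sinh(\mu_lY')\,d\mathsf t,\qquad\mu_l:=\frac{e^{3\theta(l-1)}}{V(\mathsf t)}.
\]
It is smooth and positive near $(1,1)$, and it only depends on $\alpha$ and $l$.

The $Z_j$ are uniformly bounded and uniformly Lipschitz, because the $\Xi_j$ are uniformly Lipschitz in $q'$. For $j\le n$ we can therefore substitute \eqref{3.11} for $\Theta_j$ into $\Xi_j$, and average over the fast phase $k_{j+1}\xi_{j+1}$. This gives
\begin{equation}\label{3.12}
Z_{j-1}(p,q)=(-1)^jAw^2\int_{-1}^1\Gamma_l(1+wq,1+wq')\,\chi(p')\,\calB(Z_j(p',q'))\,dp'+o(1),
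\end{equation}
where
\[
\calB(Z):=\frac1{2\pi}\int_0^{2\pi}\exp\big(2\ii\vartheta+\ii\,\Im(Ze^{\ii\vartheta})\big)\,d\vartheta.
\]
The function $\calB$ is $1$-Lipschitz and $|\calB(Z)|=|J_2(|Z|)|\le|Z|^2$, with $J_2$ the Bessel function.

\head{The Silent and the Active Chain}

Suppose that $l\ge3$, or that $l=1$ and $g=0$. Then $Z_n=0$, and \eqref{3.12} gives $\|Z_{j-1}\|_\infty\le C\|Z_j\|_\infty^2+\epsilon_{j-1}$ with some $\epsilon_j\downarrow0$. Downward induction yields $\|Z_j\|_\infty\le2\epsilon_j$ as long as $4C\epsilon_j\le1$. Hence $\Theta_j=o(1)$.

If $l\ge3$, then \eqref{3.10} now shows that the term $i=j+1$ in \eqref{3.9} is also $o(B_jh_j)$, so $e_l=0$. This and \eqref{3.8} prove by downward induction that $e_2=0$. All of the above therefore applies with $l=1$. In that case $\calO_j$ is, up to $o(1)$, the maximum of $|\Theta_j|$ over the particles starting in $E_j'(0)$. In particular, $\calO_j(\omega_{n,0})=o(1)$.

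Finally, let $r_*=3.05\ldots$ be the point where $J_2$ attains its maximum on $(0,\infty)$. Let $g_*:=J_2(r_*)\in(0,1)$, and define $A$ by
\[
Aw^2\,\Gamma_1(1,1)\int_{-1}^1\chi=r_*/g_*.
\]
Take $l=1$ and $g=g_*$. The constants in the terms $O(w)$ below only depend on $\alpha$ and $\chi$. From \eqref{3.11} we have $Z_n=\pm r_*+O(w)$, as well as $Z_j(p,q)=Z_j(p,0)+O(w)$ for all $j$. Using this in \eqref{3.12}, we see that each $Z_j$ is within $O(w)+o(1)$ of the constant $z_j:=Z_j(0,0)$. Then \eqref{3.12} becomes
\[
|z_{j-1}|=\frac{r_*}{g_*}\big|J_2(|z_j|)\big|+O(w)+o(1).
\]
The map on the right fixes $r_*$ and has zero derivative there. So for some $\epsilon\in(0,\frac12)$ it sends $[r_*-\epsilon,r_*+\epsilon]$ into $[r_*-\frac\epsilon2,r_*+\frac\epsilon2]$. If $w$ is small, downward induction gives $||z_j|-r_*|\le\epsilon$ for all large $j\le n$. By \eqref{3.11}, there is then a point with $|p|,|q|\le\frac12$ where $|\Theta_j|>\frac94$. The particle that is there at time $t_{j+1}$ started in $E_j'(0)$, because $\delta_j(t_{j+1})\lesssim1$. Hence $\calO_j(\omega_{n,g_*})>2$. \qed

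\section{Proof of Lemma \ref{L.2.2}}\label{S4}

We now use the original coordinates of $\Omega$, and view $y$, $\hat y$, and $G$ as functions on $\Omega$. We will let time and particle positions be complex, while particle labels $v\in\bbR^2$ remain real. For $X\in\bbC^2$ let
\[
\calK(X):=\frac{(-X_2,X_1)}{2\pi(X_1^2+X_2^2)}.
\]
Let $U\subseteq\bbR^2$ be a closed disc or annulus with outer radius $d$, and let $0<\ell\le\frac d2$. For $X:U\to\bbC^2$ put
\[
|X|_\ell:=\|\nabla X\|_\infty+\ell^{1/2}[\nabla X]_{C^{1/2}},\qquad\calV_\omega[X](v):=\int_U\calK(X(v)-X(v'))\,\omega(v')\,dv'.
\]
We call $X$ {\it $M$-regular} if $|X|_\ell\le M$ and both maps $Z=X_1\pm\ii X_2$ satisfy $|Z(v)-Z(v')|\ge|v-v'|/M$.

\begin{lemma}\label{L.4.1}
Let $\omega$ vanish on $\partial U$ and satisfy $|\omega|+\ell|\nabla\omega|\le B$, and let $X$ be $M$-regular. Then $\calV_\omega$ is holomorphic on $\{X':|X'-X|_\ell<\frac1{10M}\}$. There it and its first two derivatives are bounded by $C_MB\ln\frac d\ell$ in the norm $d^{-1}\|\cdot\|_\infty+|\cdot|_\ell$.
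\end{lemma}

\begin{proof}
We have $\calK_1\mp\ii\calK_2=\mp\ii/(2\pi(X_1\pm\ii X_2))$. So the components of $\calV_\omega[X]$ are linear combinations of the functions $(\mathcal Cf)\circ Z$, where $\mathcal C$ is the Cauchy transform and $f:=(\omega/|\det\nabla Z|)\circ Z^{-1}$. This $f$ has support of diameter $\lesssim d$ and satisfies $\|f\|_\infty+\ell^{1/2}[f]_{C^{1/2}}\lesssim B$. The classical estimates \cite[Lemmas 4.5 and 4.6]{MB} give
\[
\|\mathcal Cf\|_\infty\lesssim Bd,\qquad\|\nabla\mathcal Cf\|_\infty\lesssim B\ln\tfrac d\ell,\qquad[\nabla\mathcal Cf]_{C^{1/2}}\lesssim B\ell^{-1/2}.
\]
This proves the bound on $\calV_\omega$ for all $X'$ with $|X'-X|_\ell<\frac1{5M}$, since these are $2M$-regular. Each $\calV_\omega[X'](v)$ is holomorphic in $X'$, so the rest follows from Cauchy's formula.
\end{proof}

The solution of $\dot X=\calV_\omega[X]$ with $X(0,v)=v$ is the {\it free flow} of $\omega$. For real $t$ it is the Euler flow in the whole plane. We will solve such equations along the segments from $0$ to the points of a convex set of complex times, using Gr\"onwall's inequality and continuity arguments on each segment. The resulting solutions are holomorphic in $t$.

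For $\gamma\in(0,1)$, let
\[
D(\gamma):=\big\{|\Im t|<\tfrac\pi4,\ |\tanh t|<\gamma\big\}=\big\{|\Im t|<\tfrac\pi4,\ \cos(2\,\Im t)>\epsilon_\gamma\cosh(2\,\Re t)\big\},
\]
with $\epsilon_\gamma:=\tanh\ln\frac1\gamma$. This is a bounded convex set. Let $\varsigma\in(0,1)$ be fixed. On $\varsigma D(\gamma)$ we have $\cos(2\,\Im t)\ge\cos\frac{\varsigma\pi}2$ and $\epsilon_{\gamma^5}\cosh(2\,\Re t)\le5\epsilon_\gamma^{1-\varsigma}$. Therefore
\begin{equation}\label{4.1}
\varsigma D(\gamma)\subseteq D(\gamma^5)\qquad\text{for all $\gamma$ close enough to $1$.}
\end{equation}
Our cells will be rescaled copies of the vorticities from the next lemma, which we prove in Section \ref{S5}.

\begin{lemma}\label{L.4.2}
For each $\gamma\in(0,1)$ there is $M$ such that the following holds for all large $\Lambda$ and all $0<\eps\le\exp(-\Lambda^{5/4})$. Let $\varphi$ be holomorphic on $\Lambda^{-1}D(\gamma)$, real on $\bbR$, and bounded by $1$. Then there are smooth even functions $\zeta^0,\zeta^1$ with zero mean, supported inside the unit disc, such that $|\zeta^k|+\eps|\nabla\zeta^k|\le M$. Their free flows $X^0,X^1$ on the unit disc exist and are $M$-regular with $\ell=\eps$ for $t\in\Lambda^{-1}D(\gamma)$, and
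\[
\Big|\int\zeta^1X_1^1X_2^1\,dv-\int\zeta^0X_1^0X_2^0\,dv-\eps^{20/3}\varphi(t)\Big|\le\eps^{6.95}\qquad\text{for }t\in\Lambda^{-1}D(\gamma^5).
\]
\end{lemma}

\head{Holomorphic Approximations of the Target}

Let $a_*:=s_*'$. There is $\vartheta_0>0$, only depending on $\alpha$, such that
\[
|a_*(t)|\lesssim e^{-3\alpha j_0/4}\exp\big(-\tfrac\alpha2|t|^{-3}\big)\qquad\text{on }\Sigma:=\{0<|t|\le1,\ |\arg t|\le\vartheta_0\}.
\]
Let $\beta:=\theta/4$, $c_1:=\frac\alpha5\sin^3\vartheta_0$, and $\varsigma:=(1+\frac\beta{1000})^{-1/3}$. Fix $\gamma$ such that \eqref{4.1} holds and $c_1({\rm artanh}\,\gamma)^3\ge320$. For large $m\in\bbN$ put
\[
T_m:=\varsigma^m,\qquad D_m:=T_mD(\gamma),\qquad\eta_m:=\exp(-c_1T_m^{-3}),\qquad\text{so that}\quad\eta_{m+1}=\eta_m^{1+\beta/1000}.
\]
Let $F_m$ be the Cauchy integral of $a_*$ over the part of $\partial\Sigma$ where $|t|\ge T_m/\sin\vartheta_0$. This contour has distance $\gtrsim T_m$ from $D_m$. So $F_m$ is holomorphic on $D_m$ and real on $\bbR$, and for large $m$, uniformly in $j_0$,
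\begin{equation}\label{4.2}
|F_{m+1}-F_m|\le\eta_m^2\quad\text{on }D_{m+1},\qquad|F_m-a_*|\le\eta_m^2\quad\text{on }D_m\cap(0,\infty).
\end{equation}
For fixed $m$, we also have $F_m\to0$ uniformly on $D_m$ as $j_0\to\infty$.

\head{Systems of Blobs}

Let $c_i\in\Omega$ be the center of blob $i$, that is, the point with $p=q=0$ at time $0$ for a wave, and $\calT^{-1}(\ii h_i)$ for a cell. Let $r_i:=|c_i|$, so $r_i^2\approx h_i^{1+\alpha}$. There is $\delta>0$, only depending on $\alpha$, such that $|\ln\frac y{h_i}|<\frac1{10}$ on the disc $B(c_i,10\delta r_i)\subseteq\Omega$. By Poisson's formula, a harmonic function on this disc extends holomorphically, with a comparable bound, to the ball $\mathbf B_i:=\{X\in\bbC^2:|X-c_i|<\delta r_i\}$. We extend in this way $y$, $\hat y$, and, in both variables,
\[
G_{ij}:=G\quad(i\ne j),\qquad G_{ii}(v,v'):=G(v,v')-\frac1{2\pi}\ln\frac{|v-v'|}{r_i}.
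\]
The formula for $G$ shows that on $\mathbf B_i\times\mathbf B_j$,
\begin{equation}\label{4.3}
|G_{ij}|\lesssim e^{-|i-j|},\qquad\text{and}\qquad\big|G_{ij}+\tfrac1\pi y\otimes\hat y\big|\lesssim(h_i/h_j)^2\quad\text{if }h_i<h_j.
\end{equation}

Each blob will have a closed disc $U_i$ centered at $c_i$ that contains its support, a length $\ell_i$, and a reference flow $X_i^\circ$ on $U_i$. For a wave, $U_i$ has radius $\frac\delta4r_i$, which is possible for small $w$. We also let $\ell_i:=r_i/N_i$ and $X_i^\circ(t,v):=v$. A cell will have the form
\begin{equation}\label{4.4}
\omega_0^i(v)=T_m\,\zeta^k\big(d_i^{-1}\mathsf R_i^{-1}(v-c_i)\big),
\end{equation}
with $\mathsf R_i$ a rotation, $d_i\le h_i^{5/2}$, and $\zeta^k$ from Lemma \ref{L.4.2} with $\Lambda=T_m^{-2}$ and some $\eps\ge h_i$. Then $U_i$ has radius $d_i$, $\ell_i:=\eps d_i$, and $X_i^\circ$ is the free flow. It is $M$-regular on $D_m$, and we only consider times from $D_m$ when this cell is present. Let
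\[
\|Y\|_i:=r_i^{-1}\|Y\|_{L^\infty(U_i)}+|Y|_{\ell_i}.
\]
All blobs will have small heights and satisfy $\|\omega_0^i\|_{L^1}\lesssim h_i^{3\beta}r_i^2$.

For a finite set $\calI$ of blobs and a function $F(t)$, consider the system
\begin{equation}\label{4.5}
\dot X_i=\calV_{\omega_0^i}[X_i]+\nabla^\perp\Psi_i(t,X_i),\qquad X_i(0,v)=v\qquad(i\in\calI),
\end{equation}
where $\Psi_i:=Fy+\sum_j\Psi_{ij}$. Its {\it output} is $a:=\sum_ja_j$. Here, for $j\in\calI$,
\[
\Psi_{ij}(t,X):=\int G_{ij}(X,X_j(t,v))\,\omega_0^j(v)\,dv,\qquad a_j(t):=\frac1\pi\int\hat y(X_j(t,v))\,\omega_0^j(v)\,dv.
\]
As long as $X_j$ takes values in $\mathbf B_j$, we have on $\mathbf B_i$,
\begin{equation}\label{4.6}
|\Psi_{ij}|\lesssim\mu_jh_j^{1+\alpha}e^{-|i-j|}\qquad\text{and}\qquad|a_j|\lesssim\mu_jh_j^\alpha,
\end{equation}
with $\mu_j=h_j^{3\beta}$. We also allow the two sums to contain {\it external} terms $j\notin\calI$. These are given functions, holomorphic in $X$, that satisfy \eqref{4.6} with some $\mu_j\le h_j^{3\beta}$. For $F=0$ and real times, \eqref{4.5} is the Euler flow and $a$ is \eqref{2.2}. The auxiliary term $Fy$ removes the singular flow at the corner when $a$ is close to $F$.

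\begin{lemma}\label{L.4.3}
The following hold on any segment of times starting at $0$.

(i) Assume that $|a-F|\le h_i^{\alpha+\beta}$ for all $i\in\calI$, and that all external terms have smaller heights than all $i\in\calI$. Then
\begin{equation}\label{4.7}
|\Psi_i|\lesssim h_i^\beta r_i^2\quad\text{on }\mathbf B_i,\qquad\|X_i-X_i^\circ\|_i\le h_i^{\beta/2}\qquad(i\in\calI).
\end{equation}
In particular, the solution can be continued for as long as the assumption holds.

(ii) Let $X$ and $X'$ satisfy \eqref{4.5} and \eqref{4.7}, with the same $\calI$, with functions $F$ and $F'$, and with any external terms. Let $L:=\max\calI$, and let $S$ be the sum of $\mu_jh_j^{\alpha+\beta}$ over the external terms of both systems. Then
\[
\sum_{i\in\calI}|a_i(t)-a_i'(t)|\lesssim\int_0^te^{CL|t-t'|}\big(|F(t')-F'(t')|+S\big)\,|dt'|.
\]
\end{lemma}

\begin{proof}
(i) Write $\Psi_i=(F-a)y+\sum_j(\Psi_{ij}+a_jy)$. By \eqref{4.3} and \eqref{4.6}, the $j$-th term is $O(h_ih_j^{\alpha+3\beta})$ if $h_j\le h_i$, and $O(h_i^2h_j^{3\beta-\kappa})$ otherwise. Since $3\beta<\kappa$, the first bound follows. By Cauchy's estimates, the last term in \eqref{4.5} then has $\|\cdot\|_i$-norm $O(h_i^\beta)$. For a wave, Lemma \ref{L.4.1} shows that so does the first term. For a cell, the first term has Lipschitz constant $O(\ln\frac1{h_i})$ near $X_i^\circ$, and $|t|\lesssim T_m$. Gr\"onwall's inequality gives $\|X_i-X_i^\circ\|_i\lesssim h_i^{\beta-CT_m}$. This improves on the second bound, so a continuity argument applies.

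(ii) Let $Y:=\max_{i\in\calI}h_i^{\alpha+\beta}\|X_i-X_i'\|_i$. For all $i,j$ we have
\[
h_i^{\alpha+\beta}(h_j/h_i)^{1+\alpha}e^{-|i-j|}\le h_j^{\alpha+\beta}.
\]
For $j\in\calI$, the differences $\Psi_{ij}-\Psi_{ij}'$ and $a_j-a_j'$ satisfy \eqref{4.6} with $\mu_j=h_j^{3\beta}\|X_j-X_j'\|_j$. Hence
\[
h_i^{\alpha+\beta}r_i^{-2}|\Psi_i-\Psi_i'|\lesssim|F-F'|+S+Y\qquad\text{and}\qquad\sum_{i\in\calI}|a_i-a_i'|\lesssim Y.
\]
By Lemma \ref{L.4.1} and \eqref{4.7}, the right-hand side of \eqref{4.5} with $\Psi_i$ fixed has Lipschitz constant $O(L)$ in $X_i$. Gr\"onwall's inequality for $Y$ finishes the proof.
\end{proof}

\head{Construction of the Cells}

We will find increasing finite sets of blobs $\calI_m$, for all $m\ge m_0$. The waves in $\calI_m$ will be those with $h_j^{\alpha+2\beta}\ge\eta_m$, and the cells will have heights $\gtrsim\eta_{m-1}^{1/10}$. The system \eqref{4.5} with $\calI_m$, $F_m$, and no external terms will have a solution on $D_m$, whose output $a^{(m)}$ satisfies
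\begin{equation}\label{4.8}
|a^{(m)}-F_m|\le\eta_m\qquad\text{on }D_m.
\end{equation}
We choose $m_0$ large, independently of $j_0$. Then we choose $j_0$ so large that $\calI_{m_0}:=\emptyset$ has these properties.

Assume that $\calI_m$ is given. Apply Lemma \ref{L.4.2} with
\[
\Lambda:=T_m^{-2},\qquad\eps:=\eta_m^{\beta/200},\qquad\varphi(T_mt):=\eta_m^{-1}\big(F_m(t)-a^{(m)}(t)\big).
\]
This is allowed because $\ln\frac1\eps\approx\Lambda^{3/2}$. Choose two distinct indices $i_0,i_1\in\frac13\bbN\setminus\bbN$ with heights $h\approx\eta_m^{1/10}$, so that $h^{\beta/2}\approx\eps^{10}$. The Hessian of the harmonic function $\hat y=\Im(-1/\calT)$ at $c_{i_k}$ has size $\approx h^{-1}r_{i_k}^{-2}$. We can therefore choose the rotations and radii in \eqref{4.4} so that for $k=0,1$, the quadratic Taylor term of
\[
X\mapsto\tfrac1\pi T_md_{i_k}^2\,\hat y(c_{i_k}+d_{i_k}\mathsf R_{i_k}X)
\]
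is $(-1)^{k+1}QX_1X_2$, where $Q:=\eta_m\eps^{-20/3}$. Then $d_{i_k}^4\approx Qh^{2+\alpha}/T_m\le h^{11}$. We obtain $\calI_{m+1}$ by adding to $\calI_m$ these two cells and the required waves. Note that \eqref{2.7} will hold, because $\sum_mT_m<\infty$.

Consider the new system on a segment in $D_{m+1}$ on which \eqref{4.7} holds. Let $i$ be one of the new cells. It has zero mean, and its dipole moment $P:=\int\omega_0^iX_i\,dv$ vanishes initially. The kernel $\calK$ is odd, so $\dot P=\int\omega_0^i\nabla^\perp\Psi_i(X_i)\,dv$. Taylor expansion at $X_i(t,c_i)$ gives
\[
|\dot P|\lesssim h^\beta\big(|P|+T_md_i^4/r_i\big),\qquad\text{so}\qquad|P|\lesssim h^\beta T_md_i^4/r_i.
\]
The same expansion and \eqref{4.7} now show that for any holomorphic $\Phi$ on $\mathbf B_i$ with $|\Phi|\le1$,
\[
\int\omega_0^i\,\Phi(X_i)\,dv=\frac12\int\omega_0^i\,\nabla^2\Phi(c_i)[X_i^\circ-c_i,X_i^\circ-c_i]\,dv+O\big(h^{\beta/2}T_md_i^4r_i^{-2}\big).
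\]
This has two consequences. First, the new cells satisfy \eqref{4.6} with $\mu_i=Qh^{-\alpha}$. Second, by \eqref{4.1} and Lemma \ref{L.4.2},
\[
a_{i_0}+a_{i_1}=F_m-a^{(m)}+O(Q\eps^{6.95}).
\]
The new waves have $h_j^{\alpha+2\beta}<\eta_m$, and $\alpha+2\beta<1$. So the sum of their $h_j^{\alpha+3\beta}$ is $O(\eta_m^{1+\beta})$.

We now compare the blobs from $\calI_m$ in the old and the new system by Lemma \ref{L.4.3}(ii), treating all new blobs as external. Here $L\lesssim\ln\frac1{\eta_m}$ and $|t|\lesssim T_m$. With \eqref{4.2}, we obtain
\[
|a^{(m+1)}-F_{m+1}|\lesssim Q\eps^{6.95}+\eta_m^{-CT_m}\big(\eta_m^2+\eta_m^{1+\beta}+Qh^\beta\big)\lesssim\eta_m\eps^{1/4}=\eta_m^{1+\beta/800}.
\]
For large $m_0$, the left-hand side is therefore at most $\eta_{m+1}$. This is less than $\frac12h_i^{\alpha+\beta}$ for all $i\in\calI_{m+1}$. By Lemma \ref{L.4.3}(i) and continuity, the solution exists on all of $D_{m+1}$ and \eqref{4.8} holds for $m+1$. This completes the construction. All blobs lie in any given neighborhood of $0$ if $m_0$ is large.

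\head{The Unforced Solutions}

It remains to prove \eqref{2.12}. Let $j$ be large and $n\ge\frac34j$, and write $T:=t_j$ and $E:=R_j^\alpha$, so $j\le2T^{-3}$. Let $m$ be the largest index with $T\in D_m$. Then $T\ge\frac12T_m\,{\rm artanh}\,\gamma$, and the choice of $\gamma$ gives $\eta_m\le h_j^{20}$.

Let $\calI$ consist of all blobs with $h_i^{\alpha+2\beta}\ge E$. Their heights exceed $R_j\ge h_n$, so they belong to $\calI_m$ and are present in $\omega_{n,g}$. We treat all the other blobs of these two systems as external. For $\omega_{n,g}$, Lemma \ref{L.2.1} shows that these blobs, including the seed, remain in $\{|\ln\frac y{h_i}|\le\frac1{10}\}$. Since $|G|\lesssim yy'|z-z'|^{-2}$ and $\hat y\le y^{-1}$, they satisfy \eqref{4.6} with $\mu_i=h_i^{3\beta}$. So in both systems, the sum of $\mu_ih_i^\alpha$ over the external terms is $O(E^{1+\beta})$.

The flow of $\omega_{n,g}$ solves \eqref{4.5} with $F=0$. Lemma \ref{L.4.3}(i) applies to it for as long as $|a|\le E^{(\alpha+\beta)/(\alpha+2\beta)}$. During this time, Lemma \ref{L.4.3}(ii), \eqref{4.2}, and \eqref{4.8} give, for $t\le T$,
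\[
|a(t)-a_*(t)|\lesssim E^{1+\beta}+\int_0^Te^{CT^{-3}(T-t')}\big(|a_*(t')|+E^{1+\beta}\big)\,dt'\lesssim E.
\]
For the last inequality we used $e^{CT^{-2}}E^\beta\le1$, the bound $|a_*|\lesssim|\nu'|e^{-3\alpha\nu/4}$, and
\[
CT^{-3}(T-t')\le\tfrac\alpha4\big(\nu(t')-\nu(T)\big)\qquad\text{for small }T.
\]
So $|a|\lesssim T^{-4}E$, which improves on the assumption. The seed only makes $a$ jump by $O(E^{1+\beta})$, so the estimate holds on all of $[0,T]$.

Finally, $\psi_y(x,0)=-\frac1\pi\int y'|x-z'|^{-2}\omega\,dA$ and $|\omega|\,dA\lesssim|z'|^{-\kappa}dx'dy'$. Splitting this integral at $|z'|=2|b|$ gives $|\psi_y(b)-\psi_y(0)|\lesssim|b|^\alpha$. Hence $|\dot s-a|\lesssim|s|$, and so $|\dot s-\dot s_*|\lesssim|s-s_*|+E$ on $[0,T]$. This yields \eqref{2.12}. \qed

\section{Proof of Lemma \ref{L.4.2}}\label{S5}

Constants in this section only depend on $\gamma$, and all times satisfy $|t|\lesssim\Lambda^{-1}$. We write $O_*(\eps^r)$ for quantities bounded by $\eps^{r-o(1)}$ as $\Lambda\to\infty$. Factors $e^{C\Lambda}$ can be absorbed in this notation. So can the Gr\"onwall factors $\exp(C\Lambda^{-1}\ln\frac1\eps)$ that come from Lemma \ref{L.4.1}. All vorticities below are even, so all flows are odd in $v$. Let
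\[
\mathsf D:={\rm diag}(1,-1),\qquad\mathsf F_\phi:={\rm diag}(e^\phi,e^{-\phi}).
\]
If $X=\mathsf F_\phi v$ and $v$ is viewed as a complex number, then $X_1+\ii X_2=v\cosh\phi+\bar v\sinh\phi$, and $X_1-\ii X_2$ is the same with $v$ and $\bar v$ interchanged. So these maps are uniformly regular for $\phi\in D(\gamma)$.

\head{A Vortex with Large Strain}

Take a smooth $\chi_\Lambda:(0,\infty)\to[0,1]$ supported in $(e^{-\Lambda-1},1)$, with $|r\chi_\Lambda'|\lesssim1$ and $\int\chi_\Lambda\frac{dr}r=\Lambda$. Let $l(r):=\int_r^1\chi_\Lambda(r')\frac{dr'}{r'}$. Let $S_\Lambda$ be a symmetric mollification of $S(\vartheta):=\frac\pi2\sgn(\sin2\vartheta)$ at scale $\Lambda^{-1}$, and define
\[
\zeta^0(v):=\chi_\Lambda(|v|)S_\Lambda(\arg v),\qquad\bar X(t,v):=\mathsf F_{t\,l(|v|)}\,v.
\]
We have $t\,l(|v|)\in D(\gamma)$ by convexity, and $|v|\,|\nabla(t\,l(|v|))|\lesssim\Lambda^{-1}$. So $\bar X_1\pm\ii\bar X_2$ are uniformly bi-Lipschitz.

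We claim that
\begin{equation}\label{5.1}
\nabla\calV_{\zeta^0}[\bar X](v)=l(|v|)\,\mathsf D\nabla\bar X(v)+O(\ln\Lambda),
\end{equation}
which is a complex version of the computations in \cite{BC,KS}. Split $\zeta^0$ smoothly into the parts where $|v'|\ll|v|$, $|v'|\approx|v|$, and $|v'|\gg|v|$. The first contributes $O(1)$. The second contributes $O(\ln\Lambda)$, by Lemma \ref{L.4.1} with $\ell=|v|/\Lambda$. In the third we can replace $\nabla\calK(\bar X(v)-\bar X(v'))$ by $\nabla\calK(\bar X(v'))$, and $S_\Lambda$ by $S$, with total error $O(1)$. It then suffices to note that for $\phi\in D(\gamma)$,
\[
\int_0^{2\pi}\nabla\calK\big(\mathsf F_\phi(\cos\vartheta,\sin\vartheta)\big)S(\vartheta)\,d\vartheta=\mathsf D\int_0^1\frac{dr}{(e^{2\phi}(1-r)+e^{-2\phi}r)^2}=\mathsf D.
\]

Since $\partial_t\bar X=l(|v|)\mathsf D\bar X$, it follows from \eqref{5.1} that $\partial_t\bar X-\calV_{\zeta^0}[\bar X]$ has gradient $O(\ln\Lambda)$. The H\"older seminorm of this gradient is at most $e^{C\Lambda}$. So for $\ell_0:=e^{-C'\Lambda}$ with a large $C'$, the residual has $|\cdot|_{\ell_0}$-norm $O(\ln\Lambda)$. In this norm, Lemma \ref{L.4.1} gives the Lipschitz constant $O(\Lambda)$. Hence the free flow $X^0$ exists on $\Lambda^{-1}D(\gamma)$ and
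\begin{equation}\label{5.2}
|X^0-\bar X|_{\ell_0}\lesssim\Lambda^{-1}\ln\Lambda.
\end{equation}

The field $X\mapsto\int\calK(X-X^0(v'))\zeta^0(v')\,dv'$ is holomorphic for $|X|\le ce^{-\Lambda}$, odd, and divergence-free. It commutes with $\mathsf D$ because $\zeta^0$ is odd in $v_2$. So it equals $\dot\phi(t)\mathsf DX+O(e^{C\Lambda}|X|^3)$, where $\phi$ is holomorphic, real on $\bbR$, and $\phi(0)=0$. It follows that
\begin{equation}\label{5.3}
\nabla X^0(t,v)=\mathsf F_{\phi(t)}+O_*(\eps)\qquad\text{for }|v|\le\eps^{1/2},
\end{equation}
and \eqref{5.2} yields $\phi(t)=\Lambda t+o(1)$. Let $\mu:=\tanh\phi$. Then $|\mu|\le\gamma^4$ on $\Lambda^{-1}D(\gamma^5)$. By Rouch\'e's theorem, each value with $|\mu|\le\gamma^2$ is attained exactly once in $\Lambda^{-1}D(\gamma^{3/2})$.

\head{Response of the Vortex to a Quadrupole}

Let $U:=\{e^{-\Lambda-1}\le|v|\le1\}$. Let $\mathcal L(t)$ be the derivative of $\calV_{\zeta^0}$ at $X^0(t)$, acting on odd maps on $U$, and let $\mathcal U(t,t')$ be the propagator of $\dot Y=\mathcal LY$. By Lemma \ref{L.4.1}, $\mathcal U$ is uniformly bounded in $|\cdot|_{\ell_0}$. We have
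\[
\mathcal LY(v)=\int\nabla\calK(X^0(v)-X^0(v'))\,(Y(v)-Y(v'))\,\zeta^0(v')\,dv',
\]
with $\nabla\calK$ even and trace-free. Symmetrizing in $v$ and $v'$ shows that $\mathcal U$ preserves the form
\[
\langle Y,Y'\rangle:=\int(Y_1Y_2'-Y_2Y_1')\,\zeta^0\,dv.
\]

A quadrupole of strength $f(t)$ at the origin causes the linearized displacement
\[
Y_f(t):=\int_0^t\mathcal U(t,t')W(t')f(t')\,dt',\qquad W:=\partial_1\partial_2\calK(X^0).
\]
To first order, this changes $\int\zeta^0X_1X_2\,dv$ by
\[
\langle\mathsf DX^0,Y_f\rangle=\int_0^t\mathsf k(t,t')f(t')\,dt',\qquad\mathsf k(t,t'):=\big\langle\mathcal U(t',t)\mathsf DX^0(t),W(t')\big\rangle.
\]
The first entry in the last bracket is odd and uniformly Lipschitz, and $|W|\lesssim|v|^{-3}$. Hence $|\mathsf k|\lesssim\int_U|v|^{-2}dv\lesssim\Lambda$. The Volterra equation
\begin{equation}\label{5.4}
f(t)+\int_0^t\mathsf k(t,t')f(t')\,dt'=\eps^{20/3}\varphi(t)
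\end{equation}
therefore has a holomorphic solution on $\Lambda^{-1}D(\gamma)$. It is real on $\bbR$ and satisfies $|f|\lesssim\eps^{20/3}$.

\head{Realizing the Quadrupole}

We can write $\eps^{-6}\dot f\cosh^2\phi=\sum_{n\ge0}f_n\mu^n$ for $|\mu|\le\gamma^2$. The $f_n$ are real, and Cauchy's estimates give $|f_n|\lesssim\Lambda\eps^{2/3}\gamma^{-2n}$. Choose $N$ with $\gamma^{2N}\approx\eps^{1/2}$. Then $|f_n|\le\eps^{1/7}$ for $n\le N$, and
\begin{equation}\label{5.5}
\dot f=\frac{\eps^6}{\cosh^2\phi}\sum_{n\le N}f_n\mu^n+O(\eps^7)\qquad\text{on }\Lambda^{-1}D(\gamma^5).
\end{equation}
Fix a real $\varrho\in C_c^\infty((1,2))$ with $\pi\int\varrho^2\frac{dr}r=1$. Define a real even function $\zeta$ through its unitary Fourier transform,
\[
\hat\zeta(re^{\ii\vartheta}):=\varrho(r)\Big(1-\sum_{n\le N}\frac{f_n}{n+1}\cos(2n+2)\vartheta\Big)^{1/2}.
\]
All its Schwartz seminorms are uniformly bounded. The function $\tilde\zeta:=\Delta^2\big(\chi(\eps^{1/2}|\cdot|)\Delta^{-2}\zeta\big)$ differs from $\zeta$ by less than any power of $\eps$, and its moments of order at most $3$ vanish. Also fix a smooth $\zeta_*$ supported in the unit disc, odd in each variable, with $\int\zeta_*v_1v_2\,dv=1$. We let
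\[
\zeta^1:=\zeta^0+\zeta',\qquad\zeta'(v):=\eps\,\tilde\zeta(v/\eps)+\eps^{-4}f(0)\,\zeta_*(v/\eps).
\]
Then $\zeta'$ is supported in $\{|v|\le\eps^{1/2}\}$, and it satisfies $|\zeta'|+\eps|\nabla\zeta'|\lesssim\eps$ and $\int|\zeta'||v|^jdv\lesssim\eps^{3+j}$ for each $j\ge0$.

By Lemma \ref{L.4.1}, $X^0$ solves the equation for the free flow of $\zeta^1$ up to an error $O_*(\eps)$. So $X^1$ exists on $\Lambda^{-1}D(\gamma)$ and
\begin{equation}\label{5.6}
|X^1-X^0|_\eps=O_*(\eps).
\end{equation}
This proves all claims of the lemma except the last one. From now on, $t\in\Lambda^{-1}D(\gamma^5)$.

Let $\mathsf M:=\int\zeta'\,X^1\otimes X^1\,dv$. On the support of $\zeta'$, the velocity generated by $\zeta^0$ is $\mathsf AX^1+O(e^{C\Lambda}|v|^3)$, with $\mathsf A=\dot\phi\mathsf D+O_*(\eps)$ and $|\mathsf A|\lesssim\Lambda$. Symmetrizing the self-interaction, we obtain
\[
\dot{\mathsf M}=\mathsf A\mathsf M+\mathsf M\mathsf A^T+\iint\mathsf N\big(X^1(v)-X^1(v')\big)\zeta'(v)\zeta'(v')\,dvdv'+O_*(\eps^7),
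\]
where $\mathsf N(X)$ is the symmetric part of $X\otimes\calK(X)$. This is homogeneous of degree $0$. By \eqref{5.3} and \eqref{5.6}, the double integral is thus $\eps^6\mathsf S(\phi)+O_*(\eps^7)$, where
\[
\mathsf S(\phi):=\iint\mathsf N\big(\mathsf F_\phi(v-v')\big)\zeta(v)\zeta(v')\,dvdv'.
\]

To compute $\mathsf S$, let $\phi$ be real and $\psi:=\Delta^{-1}(\zeta\circ\mathsf F_\phi^{-1})$. Then $\mathsf S$ is twice the symmetric part of $\int\Delta\psi\;v\otimes\nabla^\perp\psi\,dv$. Integration by parts gives
\[
\mathsf S_{11}=-\mathsf S_{22}=2\int\partial_1\psi\,\partial_2\psi,\qquad\mathsf S_{12}=\int\big((\partial_2\psi)^2-(\partial_1\psi)^2\big).
\]
The first integral vanishes because $\hat\zeta$ is even in each variable. Viewing the frequency $k$ as a complex number, Plancherel's theorem and expansion in powers of $\tanh\phi$ give
\[
\mathsf S_{12}=-\int\hat\zeta(k)^2\,\Re\frac1{(k\cosh\phi-\bar k\sinh\phi)^2}\,dk=\frac1{\cosh^2\phi}\sum_{n\le N}f_n\tanh^n\phi.
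\]
These identities extend to $|\Im\phi|<\frac\pi4$ by analyticity.

Let $\mathsf E:=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. We have $\mathsf M(0)=f(0)\mathsf E$ and $\mathsf D\mathsf E+\mathsf E\mathsf D=0$, so \eqref{5.5} and Gr\"onwall's inequality yield
\[
\mathsf M(t)=f(t)\mathsf E+O_*(\eps^7).
\]
Now expand $\calK$ to the fourth order. The zeroth-order term vanishes because $\zeta'$ has zero mean, and the odd terms vanish by parity. Hence
\[
\calV_{\zeta'}[X^1]=fW+O_*(\eps^7)\qquad\text{on }U,
\]
in the norm $|\cdot|_{\ell_0}$. So on $U$, both $X^1$ and $X^0+Y_f$ solve $\dot X=\calV_{\zeta^0}[X]+fW$ up to errors $O_*(\eps^7)$, the latter by the bound on second derivatives in Lemma \ref{L.4.1}. They therefore differ by $O_*(\eps^7)$, and
\[
\int\zeta^1X_1^1X_2^1\,dv-\int\zeta^0X_1^0X_2^0\,dv=f+\langle\mathsf DX^0,Y_f\rangle+O_*(\eps^7).
\]
By \eqref{5.4}, this equals $\eps^{20/3}\varphi+O_*(\eps^7)$, and the proof is complete. \qed

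\end{document}
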